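\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title[On log canonical rings in positive characteristic]
{On the log canonical ring of a log abundant pair in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that a nef and log abundant log canonical divisor on a projective dlt pair is semi-ample, in every dimension and every positive characteristic. In particular, its log canonical ring is finitely generated.
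\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is the following theorem.

\begin{thm}[Main Theorem]\label{main}
Let $(X,\Delta)$ be a projective dlt pair over an algebraically closed field $k$ of characteristic $p>0$, where $\Delta$ is a $\Q$-divisor. Assume that $K_X+\Delta$ is nef and log abundant. Then $K_X+\Delta$ is semi-ample. In particular,
$$
R(X,\Delta)=\bigoplus_{m\ge0}H^0(X,\cO_X(\lfloor m(K_X+\Delta)\rfloor))
$$
is a finitely generated $k$-algebra.
\end{thm}

Here \emph{dlt} has its original meaning: there is a projective log resolution whose exceptional locus is a divisor with all discrepancies greater than $-1$. A nef divisor is \emph{abundant} if its Iitaka dimension $\kappa$ equals its numerical dimension $\nu$. It is \emph{log abundant} if it is abundant on $X$ and on the normalization of every lc center. This condition is also necessary for semi-ampleness. Nothing is assumed about $p$, the $F$-singularities of $X$, or the fibers of the Iitaka fibrations.

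Two steps of the proof apply to lc pairs. They also give a counterpart, for nef and abundant divisors, of Liu's theorem \cite{liu} on complex lc pairs of Kodaira dimension two.

\begin{thm}\label{lc}
Let $(X,\Delta)$ be a projective lc pair over $k$ which has a log resolution, and assume that $D=K_X+\Delta$ is nef.
\begin{enumerate}
\item $D$ is torsion on every closed subscheme on which it is numerically trivial.
\item If $D$ is abundant, and is semi-ample on the non-klt locus, then $D$ is semi-ample.
\item If $\kappa(D)=\nu(D)=2$, then $D$ is semi-ample.
\end{enumerate}
\end{thm}

\begin{cor}\label{four}
Let $(X,\Delta)$ be a projective dlt fourfold over $k$ with $K_X+\Delta$ nef. Then $K_X+\Delta$ is semi-ample if $\kappa(K_X+\Delta)=2$, or if $\kappa(K_X+\Delta)\ge3$ and $p>42$.
\end{cor}

Over $\mathbb C$, Theorem \ref{main} is due to Kawamata \cite{kaw} for klt pairs, and to Fujino--Gongyo \cite{fg} and Hacon--Xu \cite{hx} in general. Theorem \ref{lc} (2) corresponds to a theorem of Fujino \cite{fuj}. Full abundance in characteristic zero has recently been announced in \cite{oai}. In positive characteristic, the closest results concern threefolds \cite{wit,bwx,qin} and numerically trivial canonical divisors under additional hypotheses \cite{ej1}. The second case of Corollary \ref{four} uses the preprint \cite{bwx}. We do not prove the equality $\kappa=\nu$ in general, and we do not treat divisors which are not nef.

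The proofs over $\mathbb C$ use vanishing theorems and the canonical bundle formula, and both fail in characteristic $p$. The reduced boundary is a further obstacle, since sections must be glued along it and then extended from it. In \cite{liu}, the gluing rests on a torsion statement from Hodge theory. We obtain torsion from heights over function fields (Section \ref{sec4}). We glue by proving a version of Koll\'ar's theorem on $\mathbb P^1$-links \cite[Section 4.4]{kol2} without the minimal model program (Section \ref{sec5}). Finally, we pass from the boundary to $X$ by lifting sections from thickenings of the boundary (Section \ref{sec6}).

Several ideas are borrowed. Lemma \ref{weight} adapts the threshold argument of Popa--Schnell \cite{ps}, which Ejiri \cite{ej2} used in characteristic $p$. The repeated lifting follows Siu \cite{siu}. The use of test ideals in Section \ref{sec4} follows \cite{bfj,gjkm}.

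We may and do assume that $k$ is uncountable. Varieties are irreducible, and points are closed unless stated otherwise. A point is \emph{very general} if it is generic over a countable field of definition. All boundaries are $\Q$-divisors, and $q$ denotes a power of $p$.

\section{Preliminaries}

\subsection{Log smooth models}
A \emph{model} $(V,B)$ consists of a smooth projective variety $V$ of dimension $n$, a simple normal crossing $\Q$-divisor $B$ with coefficients at most one, and a birational morphism $\mu\colon V\to X$ to a normal projective variety. We require that $B^{<0}$ is $\mu$-exceptional and that $K_V+B$ is $\Q$-linearly equivalent to a pull-back from $X$. We put
$$
D=K_V+B,\qquad S=B^{=1},\qquad E=\lceil -B^{<0}\rceil,\qquad \Gamma=B+E,
$$
and fix $r>0$ such that $rD$ is integral and $\cO(rD)$ comes from $X$. Note that $\Gamma\geq0$ and $\lfloor\Gamma\rfloor=S$.

A \emph{stratum} is an irreducible component of an intersection of one or more components of $S$. The crepant blow-up of a stratum is again a model. A model is \emph{thrifty} if $\mu$ is an isomorphism at the generic point of every stratum. A dlt pair has a thrifty model. Each stratum $T$ of a thrifty model is, by adjunction, a thrifty model over the normalization of $\mu(T)$, because the different is effective \cite[Proposition 4.5]{kol2}.

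\begin{lem}\label{toroidal}
Let $\Sigma$ be a union of connected components of $S$ and let $\fa\ne0$ be an ideal. After blowing up strata of $\Sigma$ finitely many times, we have $\fa=\fa'\cdot\cO(-G_\Sigma)$ and $\fa'\supset\cO(-G')$. Here $G_\Sigma\ge0$ is supported on $\Sigma$, and $G'\ge0$ contains no stratum of $\Sigma$.
\end{lem}

\begin{proof}
For a stratum $T$, let $\fa_T\subset\cO_{V,T}$ be the smallest ideal which contains $\fa$ and is generated by monomials $z^u$ in the equations of the components of $\Sigma$. Blow-ups of strata make all the $\fa_T$ principal \cite{gow}. Let $T'$ be a new stratum dominating $T$, and let $z^{u_0}$ be a minimal generator which generates $\fa_T$ along $T'$. Some element of $\fa$ is a combination $\sum c_uz^u$ of the minimal generators with $c_{u_0}$ a unit. Divide it by $z^{u_0}$ and restrict to the generic fiber of $T'\to T$, which is toric. The result is a nontrivial combination of distinct characters, so it is nonzero. Thus $\fa=(z^{u_0})$ at the generic point of $T'$.
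\end{proof}

Suppose that $D$ is nef, and fix a very ample divisor $H_0$. A \emph{polarization} is a decomposition
$$
A=H+F\sim\mu^*A_X-F_S
$$
with the following properties. The divisor $A_X$ is very ample, $F$ and $F_S$ are effective, and $F_S$ is supported on $S$. The divisor $H$ is very ample, $jD+H$ is free for all $j\in r\Z_{\ge0}$, and both $H-E-(n+1)H_0$ and $H-E-S-(n+1)H_0$ are ample.

Polarizations exist by the bigness of $\mu^*A_X$ and Fujita vanishing. By Lemma \ref{toroidal}, after blowing up strata we can arrange that $F$ contains no stratum. On a thrifty model we can arrange this without blowing up, and with $F_S=0$. Since $E$ is exceptional and has no component in $S$,
\begin{equation}\label{sat}
H^0(V,M+E)=H^0(V,M)
\end{equation}
whenever $M\sim A+\mu^*N-N_S$, with $N$ Cartier and $N_S\ge0$ supported on $S$.

In Section \ref{sec5} we also use models which are projective over an affine variety. Fujita vanishing holds in that setting by \cite[Theorem 1.5]{keeler1}.

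\subsection{The Cartier operator}
We regard sections of $\cO(N)$ as rational functions. The order of a section at a point means the multiplicity of its zero divisor. Let $\omega$ be a rational top form with divisor $K_V$. For $q=p^e$, the $e$-th iterate of the Cartier operator sends $\varphi\omega$ to $\Tr(\varphi)\omega$. The map $\Tr$ is additive, and $\Tr(\psi^q\varphi)=\psi\Tr(\varphi)$. If $\omega=dz_1\wedge\dots\wedge dz_n$, it sends $z^{qu+(q-1,\dots,q-1)}$ to $z^u$ and kills all other monomials. Hence
\begin{equation}\label{tr}
\Tr\bigl(\cO(\lfloor(1-q)D\rfloor+qM-\Sigma)\bigr)\subset\cO(M+E-\Sigma)
\end{equation}
for every divisor $M$ and every reduced divisor $0\le\Sigma\le S$. Also, if $v$ is the order along a prime divisor over $V$ and $a_v=1+v(\omega)$, then
\begin{equation}\label{val}
v(\Tr\varphi)+a_v\ge (v(\varphi)+a_v)/q .
\end{equation}

For divisors $N$ and $G\geq0$ and a rational number $\theta\geq0$, put
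$$
U_q(N,\theta,G)=H^0\bigl(V,\lfloor(1-q)(K_V+\Gamma)\rfloor+qN-\lceil\theta q\rceil G\bigr).
$$
The next lemma is a standard argument going back to \cite{keeler2}.

\begin{lem}\label{gen}
Let $\theta$ be sufficiently small in terms of $\Gamma$ and $G$. If $N-D-E-\theta G-nH_0$ is ample and $q\gg0$, then $\Tr U_q(N,\theta,G)$ generates $\cO(N)$ outside the union of the strata contained in $G$.
\end{lem}

\begin{proof}
By Serre vanishing, the Frobenius direct image of the sheaf defining $U_q$ is $0$-regular with respect to $H_0$. So it is globally generated. Let $x$ lie outside the given union. The restriction of $G$ to the smallest stratum through $x$, or to $V$ if $x\notin S$, has multiplicity at $x$ bounded independently of $x$. In coordinates adapted to $\Gamma$, the equation of $\lceil(q-1)\Gamma\rceil+\lceil\theta q\rceil G$ therefore contains a monomial with all exponents at most $q-1$. Thus $\Tr$ maps our sheaf onto $\cO(N)$ at $x$.
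\end{proof}

\subsection{Nef line bundles}
Let $L$ be a nef line bundle on a projective scheme. A closed subset is \emph{$L$-trivial} if $L$ has degree zero on all its curves. Two points are \emph{equivalent} if they lie in a connected $L$-trivial closed subset.

\begin{lem}\label{izumi}
Let $C$ be a complete curve in a smooth variety $V$. There is a constant $c$ such that
$$
\mult_xC\cdot\ord_xs\le M\cdot C+c\cdot\ord_{x'}s
$$
for all $x,x'\in C$, all line bundles $M$, and all nonzero $s\in H^0(V,M)$.
\end{lem}

\begin{proof}
Let $i\le\ord_{x'}s$ be the order of $s$ at a general point of $C$. The $i$-jet of $s$ gives a nonzero section of $\operatorname{Sym}^i\Omega_V\otimes M$ on the normalization of $C$. It has at least $(\ord_xs-i)\mult_xC$ zeros over $x$. Embed the pull-back of $\Omega_V$ in a sum of copies of a fixed line bundle and compare degrees.
\end{proof}

In particular, if $x$ and $x'$ are equivalent, then a bound for $\ord_{x'}s$ gives a bound for $\ord_xs$. This holds uniformly for the sections of all $jL+A$, with $A$ fixed.

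\begin{lem}\label{base}
Let $P$ be a nef Cartier divisor on a projective variety $Y$. Let $H_Y$ be a multiple of a very ample divisor $H_1$ such that all $mP+H_Y$, $m\ge0$, are $0$-regular with respect to $H_1$. For $y\in Y$ and $\rho>0$, let $\fc_{y,\rho}$ be the sum over $m$ of the base ideals of $H^0(\fm_y^\rho(mP+H_Y))$. Then the zero set of $\fc_{y,\rho}$ is $P$-trivial. If $Y$ is smooth, every equivalence class lies in a countable union of $P$-trivial closed sets.
\end{lem}

\begin{proof}
Let $C$ be a curve in the zero set. The image of $H^0(Y,mP+H_Y)$ on $C$ has dimension at most the length of $\cO_Y/\fm_y^\rho$. By regularity and Fujita vanishing, there is an $i$ such that
$$
H^0(Y,mP+H_Y)\otimes H^0(Y,iH_1)\to H^0(C,mP+H_Y+iH_1)
$$
is onto for all $m$. The target thus has bounded dimension, and $P\cdot C=0$. If $Y$ is smooth, Lemma \ref{izumi} shows that every point equivalent to $y$ is a zero of some $\fc_{y,\rho}$.
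\end{proof}

We use the following results in characteristic $p$.
\begin{itemize}
\item A nef line bundle on a projective scheme is semi-ample if it is so on the union of the subvarieties on which it is not big \cite[Theorem 0.2]{keel}. For a big line bundle on a variety, this union is a proper closed subset.
\item For a projective morphism of schemes of finite type over the uncountable field $k$, a line bundle which is semi-ample on all closed fibers is relatively semi-ample \cite[Theorem 1.2]{ct}.
\item Semi-ampleness descends along a proper surjection which has connected fibers or normal target \cite[Section 2.4]{ct}.
\item A finite set-theoretic equivalence relation on a scheme of finite type has a geometric quotient, which is an algebraic space \cite[Theorem 6]{kol1}.
\end{itemize}
Part (2) of the next lemma is a variant of \cite[Section 1.1 (III)]{ct}.

\begin{lem}\label{crit}
Let $L$ be a nef line bundle on a projective variety $V$ which is torsion on every $L$-trivial closed subscheme. Let $W\to V$ be a morphism from a projective scheme.
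\begin{enumerate}
\item If a projective morphism $f\colon W\to W_0$ has connected $L$-trivial fibers and a section $\sigma$, then $L|_W\sim_\Q f^*\sigma^*L$.
\item Suppose that $L$ is semi-ample on the normalization $W^\nu$ of $W_{\rm red}$, and that every equivalence class in $W$ lies in an $L$-trivial closed set. Then $L|_W$ is semi-ample.
\item $L$ is semi-ample if the following conditions hold.
\begin{enumerate}
\item[(a)] Every positive-dimensional subvariety of $V$ on which $L$ is not big contains an $L$-trivial curve through a very general point.
\item[(b)] Every equivalence class in $V$ lies in an $L$-trivial closed set.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bundle $L$ is $f$-semi-ample and $f$-numerically trivial. So a power descends to $W_0$, and we identify it by restricting to $\sigma$.

(2) Let $W^\nu\to Z'$ be the contraction defined by $L$, and let $R\subset Z'\times Z'$ be the image of $W^\nu\times_WW^\nu$. The equivalence relation generated by $R$ has finite classes. The iterates $R^i$ are closed. The sets $\{z\mid R^i(z)\ne R^{i+1}(z)\}$ are constructible and decreasing, with empty intersection. Since $k$ is uncountable, one of them is empty. Hence $R$ generates a finite equivalence relation, whose quotient $Z$ is a proper algebraic space.

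The map $W^\nu\to Z$ factors through the weak normalization $W_1$ of $W$ \cite[Example 5]{kol1}. Working \'etale locally on $Z$, we see that $L|_{W_1}$ is semi-ample over $Z$. So a power descends to the Stein factorization $Z_1$ of $W_1\to Z$. It is ample there, because it is ample on the finite cover $Z'$ of $Z_1$. Finally, $W_1\to W$ has connected fibers.

(3) Conditions (a) and (b) pass to every $W$. We show that $L|_W$ is semi-ample by induction on $\dim W$. By (2), we may assume that $W$ is a normal variety. If $L|_W$ is big, apply Keel's theorem. Otherwise, (a) gives a flat family of connected $L$-trivial curves covering $W$, over a projective variety of dimension $\dim W-1$. After an alteration of the base, it has a section. By (1) and induction, $L$ is semi-ample on the total space, and hence on $W$.
\end{proof}

\section{On weights and liftings}

In this section $(V,B)$ is a model with $D$ nef, and $A=H+F$ is a polarization.

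For the first lemma, the ground field $K$ is either $k$ or a finitely generated extension of $\overline{\mathbb F}_p$. In the second case, $K_V$ and $\Tr$ are taken from a variety over $\overline{\mathbb F}_p$ with generic fiber $V$, and Lemma \ref{gen} remains valid. A \emph{weight} is a function $w\colon K(V)^*\to\mathbb R\cup\{-\infty\}$ such that:
\begin{itemize}
\item $w(1)=0$ and $w(\varphi\psi)\ge w(\varphi)+w(\psi)$;
\item every $\varphi$ has a $K^*$-multiple of finite weight, and $K$ has a $p$-basis $\{\xi_i\}$ of finite weight;
\item $w(\Tr\varphi)\ge w(\varphi)/q-c$ whenever $\Tr\varphi\neq0$, with $c$ independent of $q$ and $\varphi$.
\end{itemize}
Put $c_w=c+\sum\max\{0,-w(\xi_i)\}$. Let $w_H>-\infty$ be a lower bound for the weights of some basis of $H^0(V,H)$.

\begin{lem}\label{weight}
Let $j,m\in r\Z_{>0}$, $d\in\Z_{>0}$ and $\varepsilon\in\Q_{\ge0}$ satisfy $\delta:=(1+\varepsilon m)/j<1$. Put $M=jD+A$. Let $\fd$ be the base ideal of some sections of $M$ of weight at least $t$. Let $\fb$ be the base ideal of some sections of $dmD$ of weight at least $d\beta$; it is omitted if $\varepsilon=0$. Put $a=\lceil(1-\delta)q\rceil$, $b=\lceil\varepsilon q/d\rceil$ and
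$$
\mathcal F_q=\fd^a\fb^b\cdot\cO(\lfloor(1-q)D\rfloor+qM-(q-a)F).
$$
Then $\Tr H^0(\mathcal F_q)$ is a subspace of $H^0(M)$. As $q\to\infty$, it is spanned by elements of weight at least
$$
(1-\delta)t+\varepsilon\beta+\delta w_H-c_w-o(1).
$$
\end{lem}

\begin{proof}
The inclusion follows from \eqref{sat} and \eqref{tr}. We have
$$
\mathcal F_q=\fd^a\fb^b\cdot\cO(aM+bdmD+R_q),\qquad R_q=(q-a)H+\lfloor n_qD\rfloor,
$$
where $n_q=1-q+(q-a)j-bdm$ is bounded. Finitely many of the given sections present $\bigoplus_{a,b\geq 0}\fd^a\fb^b\cO(aM+bdmD)$ as a quotient of a polynomial algebra over $\cO_V$. The kernel is a coherent sheaf on $V\times\mathbb A^N$ for some $N$. Apply Serre vanishing over $\mathbb A^N$ to it. For $q\gg0$, we find that $H^0(\mathcal F_q)$ is spanned by products of $a$ sections of the first kind, $b$ of the second kind, and a section of $R_q$. Moreover, $H^0(R_q)$ is spanned by products of $\delta q+O(1)$ basis elements of $H^0(H)$ and one element of a fixed finite set of finite weight.

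So $H^0(\mathcal F_q)$ is spanned over $K$ by elements of weight at least $q((1-\delta)t+\varepsilon\beta+\delta w_H)-O(1)$. Multiplying them by the monomials in the $\xi_i$ with exponents less than $q$ gives a spanning set over $K^q$. Now apply $\Tr$.
\end{proof}

We return to the ground field $k$.

\begin{lem}\label{rees}
Let $v$ be the order along an exceptional prime divisor of the normalized blow-up of an ideal $\mathfrak e\subset\cO_V$. If $z$ is a local equation of a smooth divisor, then $v(z)\le v(\mathfrak e)$.
\end{lem}

\begin{proof}
Suppose that $v(z)>v(\mathfrak e)$. Write the completed local ring at the center of $v$ as $R_0[[z]]$. Extend $v$ by continuity, and denote constant terms by a superscript $0$. Generators $f_i$ of $\mathfrak e$ satisfy $v(f_i-f_i^0)>v(\mathfrak e)$. Let $P$ be a homogeneous polynomial of degree $d$ over the local ring, with $P(f)\in(z)$. Then $P^0(f^0)=0$, and so $v(P(f))>d\,v(\mathfrak e)$. Thus the center of $v$ on the blow-up of $\mathfrak e$ is a proper subvariety of the strict transform of $\{z=0\}$. It has dimension at most $n-2$, which contradicts the finiteness of the normalization.
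\end{proof}

Let $\Sigma\le S$ be reduced, and assume that $F$ contains no stratum of $\Sigma$. We say that an ideal $\fd$, or a linear system with base ideal $\fd$, is \emph{good} on an open set $V^\circ$ if
$$
\cO(-F)\subset\fd+\cO(-\Sigma)\quad\text{on }V^\circ .
$$
At each point of $\Sigma\cap V^\circ$, a good system has a member whose order is bounded in terms of $F$ and $\Sigma$ alone. We write $C_{\mathfrak e}$ for the divisor defined by an ideal $\mathfrak e$ on a modification where it is invertible.

\begin{lem}[Lifting]\label{lift}
Let $\fd$ be good on $V^\circ$, and let $\fa'\supset\cO(-G')$, where $G'$ has no component in $\Sigma$. Let $\pi\colon V'\to V$ be a projective birational morphism, with $V'$ normal, which over $V^\circ$ is the normalized blow-up of $\fd\fa'$. Let $C\ge0$ be a Cartier divisor on $V'$ with $C\le aC_\fd+bC_{\fa'}$ over $V^\circ$. Let $\Theta$ be an effective divisor with support $\Sigma$ whose coefficients have sum $h$.

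Let $N$ and $L_1$ be divisors on $V$, and let $s\in H^0(\Theta,L_1)$ satisfy $\{s\ne0\}\subset V^\circ$. Assume that
$$
H^1(V',\pi^*(N+iL_1-\Theta)-C)=0\quad\text{for all }i\ge0 .
$$
Let $u$ be a section of $N-(a+2h)F-(b+h)G'$ on a neighborhood of $\Sigma$. Then for $i\gg0$ there is $\tilde u\in H^0(V',\pi^*(N+iL_1)-C)$ with $\tilde u|_\Theta=s^iu$ on $\{s\ne0\}$.
\end{lem}

\begin{proof}
On $V^\circ$ we have $\cO(-(a+2h)F)\subset\fd^{a+h}+\cO(-\Theta)$. Hence $u$ is locally congruent modulo $\Theta$ to a section of $\fd^{a+h}\fa'^{\,b+h}\cO(N)$. The difference of two such sections vanishes along $C+\pi^*\Theta$. For exceptional divisors this follows from Lemma \ref{rees}. For the others it holds because, over $V^\circ$, $C$ contains no strict transform of a component of $\Sigma$.

These local sections therefore glue to a section of $\cO_{\pi^*\Theta}(\pi^*N-C)$ over $V^\circ$. After multiplication by $s^i$, its restriction to $\{s\neq0\}$ extends to all of $\pi^*\Theta$. The vanishing of $H^1$ lifts it to $V'$.
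\end{proof}

When $V^\circ\supset\Sigma$, we take $L_1=0$ and $s=1$.

\section{On numerically trivial subschemes}\label{sec4}

\begin{thm}\label{torsion}
Let $(V,B)$ be a model with $D$ nef. Then $L=rD$ is torsion on every $L$-trivial closed subscheme.
\end{thm}

\begin{proof}
\emph{Step 1: spreading out.} Put $k_0=\overline{\mathbb F}_p$. Choose a finitely generated extension $k_0\subsetneq K\subset k$ over which the model and a polarization are defined. Choose a morphism $\mathcal V\to Q$ of normal projective $k_0$-varieties with generic fiber $V_K$, such that $L$ and $A$ extend to Cartier divisors $\mathcal L$ and $\mathcal A$. Let $\Phi$ be the pull-back of an effective ample divisor on $Q$. We choose it to contain the vertical components of $K_{\mathcal V}$, $\mathcal L$ and $\mathcal A$, and the poles of a $p$-basis of $K$. By \eqref{val},
$$
w(\varphi)=\sup\{t\mid\ord_G\varphi\ge t\ord_G\Phi\text{ for all vertical prime divisors }G\}
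$$
is a weight.

For $1<j\in r\Z$, let $t_j>-\infty$ be the supremum of those $t$ for which the sections of $jD+A$ of weight at least $t$ have base ideal containing $\cO(-F)$. Apply Lemma \ref{weight} with $\varepsilon=0$. The space $H^0(\mathcal F_q)$ contains $U_q(jD+H,0,0)$, so by Lemma \ref{gen} the new base ideal again contains $\cO(-F)$. Hence $t_j\ge(1-1/j)t_j+w_H/j-c_w$, which gives $t_j\ge w_H-c_wj$.

We add large multiples of $\Phi$ to $\mathcal L$ and $\mathcal A$. Then, for all $i\ge2$, the base ideal of $|i\mathcal L+\mathcal A|$ contains $\cO(-F)$ on the generic fiber.

Let $\mathcal Y\to\mathcal V$ be an alteration with $\mathcal Y$ smooth and projective \cite{dj}. The divisor $\mathcal L$ is pseudo-effective on $\mathcal Y$. Consider the test ideals $\ft_m=\tau_+(m\cdot\|\mathcal L\|)$. By \cite[Proposition 5.3]{mus}, $\ft_m=\tau(m\cdot\|\mathcal L+A'\|)$ for all sufficiently small ample $\Q$-divisors $A'$. These ideals have the following properties.
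\begin{enumerate}
\item[(i)] There is an ample $G$ such that $\ft_m\otimes\cO(m\mathcal L+G)$ is globally generated for all $m$ \cite[Theorem A]{mus}.
\item[(ii)] $\ft_{mm'}\subset\ft_m^{m'}$ \cite[Proposition 3.1]{mus}.
\item[(iii)] $\ft_m$ is trivial on the generic fiber $\mathcal Y_K$.
\end{enumerate}
For (iii), note that on $\mathcal Y_K$ the base ideal of $|i(\mathcal L+A')|$ contains the fixed ideal $\cO(-F)$ for large divisible $i$, while the exponent $m/i$ tends to zero.

Let $Y$ be the normalization of a component of $(\mathcal Y_K\otimes_Kk)_{\rm red}$ which dominates $V$. Let $C\to Y$ be a nonconstant map from a smooth projective curve with $\deg L|_C=0$. In the next two steps, all data are defined over a finitely generated field $K'\supset K$. We let $Q'\to Q$ be a normal projective $k_0$-variety with function field $K'$.

\emph{Step 2: $L|_C$ is torsion.} Spread $C$ out to a normal projective variety $\mathcal C$ over $Q'$ mapping to $\mathcal Y$. By (i) and (iii), $m\mathcal L+G$ has an effective member on $\mathcal C$. Its generic fiber $D_m$ has degree $G\cdot C$, which is independent of $m$. Intersect this member with an ample divisor on $\mathcal C$ and with $\dim Q'-1$ ample divisors from $Q'$. We see that the geometric points of $D_m$ have Weil height $O(m)$.

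Fix $x_0\in C(K')$. It follows that the class of $mL+G-(G\cdot C)x_0$ in the Jacobian has N\'eron--Tate height $O(m)$. Since this height is quadratic, $L|_C$ has height zero. By \cite[Chapter 6, Theorem 5.4]{lang}, a point of height zero is the sum of a torsion point and a $k_0$-point of the $K'/k_0$-trace. The latter is torsion as well.

\emph{Step 3: closed chains have finite monodromy.} Replace $L$ and $\mathcal L$ by multiples, and let $e$ be a trivialization of $L|_C$. Let $v$ be the valuation of a prime divisor of $Q'$. A point $y$ of $\mathcal Y_K$ with values in a valued extension of $(K',v)$ extends to a point of $\mathcal Y$ over the valuation ring. This defines the orders $v_y(\ft_m)$ and $v_y(e')$, for any nonzero vector $e'\in L|_y$. Put
$$
\psi_m(y,e')=v_y(\ft_m)/m-v_y(e'),\qquad\psi=\sup_m\psi_m .
$$
By (ii), $\psi=\lim\psi_{m!}$. We claim that $\psi(y,e(y))$ is finite and independent of $y\in C(K')$.

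Pull back a basis of $H^0(\ft_m\otimes\cO(m\mathcal L+G))$ to $C$, and write it as $\{s_ie^m\}$ with $s_i\in H^0(C,G)$. On the Berkovich curve of $C$ over the completion $K'_v$, we have $m\psi_m(y)=\min_iv_y(s_i)$. This function is continuous by (iii). Let $\nu_m$ be the least valuation of a coefficient of the $s_i$ in a fixed basis of $H^0(C,G)$. Then $m\psi_m(y)\ge\nu_m-O(1)$ for every $y$.

If $y$ lies over the generic point, then $v_y$ is a norm on the finite-dimensional space $H^0(C,G)\otimes K'_v$. Hence $m\psi_m(y)=\nu_m+O_y(1)$. So $\psi$ equals $\nu_\infty=\lim\nu_{m!}/m!$ at these points, and $\psi\ge\nu_\infty$ everywhere. These points are dense, so continuity gives $\psi_m\le\nu_\infty$ everywhere. Thus $\psi$ is constant.

A point $y\in C(K')$ gives a map $Q'\dashrightarrow\mathcal Y$ defined in codimension one. Some section in (i) pulls back to an effective divisor of degree $O(m)$ on $Q'$. Hence $v_y(\ft_m)=O(m)$, and the claim follows.

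Now consider a closed chain of such curves in $Y$. Transport along their trivializations multiplies a vector by some $\lambda\in K'^*$. The claim gives $v(\lambda)=0$ for every $v$. So $\lambda\in k_0^*$ is a root of unity.

\emph{Step 4: conclusion.} Let $Z\subset Y$ be $L$-trivial. Each component $Z_i$ of its normalization $Z^\nu$ is a point or receives a smooth curve $C$ such that $\operatorname{Pic}^0(Z_i)_{\rm red}\to\operatorname{Pic}^0(C)$ has finite kernel. By Step 2, a power of $L$ has a trivialization on $Z^\nu$. The ratio of its two pull-backs to $(Z^\nu\times_ZZ^\nu)_{\rm red}$ is locally constant. By Step 3, we can make this ratio one by taking a power and rescaling on each $Z_i$. A further $p$-power then descends to $Z$.

Finally, let $Z\subset V$ be $L$-trivial, and let $Y\to Y_1\to V$ be the Stein factorization. A power of $L$ is trivial on the preimage of $Z$ in $Y$, and hence on its preimage in $Y_1$. Since $V$ is normal, the norm of a trivialization trivializes a power of $L$ on $Z_{\rm red}$. A $p$-power of it extends to $Z$.
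\end{proof}

\section{On the reduced boundary}\label{sec5}

\subsection{Connectedness lemma}
Let $(V,B)$ be a model over an affine variety, with $D\sim_\Q0$. Let $\Sigma\neq\emptyset$ be a union of connected components of $S$, and let $T$ be a component of $S-\Sigma$. Fix a polarization such that $F$ contains no stratum of $\Sigma$. In this subsection, good means good on $V$. We call a $\Q$-divisor \emph{admissible} if it is $\Q$-linearly equivalent to $H'+G_\Sigma+G'$, where $H'$ is ample, $G_\Sigma\ge0$ is supported on $\Sigma$, and $G'\ge0$ contains no stratum of $\Sigma$.

\begin{lem}\label{step}
Let $M=A+P-jT$, where $j\in\Z_{\ge0}$ and $P$ is a free divisor pulled back from $X$. If $M$ is admissible and $|M|$ is good, then $|M-T|$ is good and defines an immersion on $\Sigma\setminus F$.
\end{lem}

\begin{proof}
Let $\fd$ be the base ideal of $|M|$ and let $\pi$ be its normalized blow-up. For a fixed large divisible $c$, put
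$$
a=q-c,\qquad\Theta=\Sigma+cG_\Sigma,\qquad N=\lfloor(1-q)D\rfloor+qM-T-cG'.
$$
Then
$$
\pi^*(N-\Theta)-aC_\fd\sim a(\pi^*M-C_\fd)+\pi^*(cH'+\lfloor(1-q)D\rfloor-T-\Sigma).
$$
The divisor $\pi^*M-C_\fd$ is nef, its sum with $\pi^*H'$ is ample, and the $\lfloor(1-q)D\rfloor$ fall into finitely many linear equivalence classes. So $H^1$ of this divisor is zero for $q\gg0$, by Fujita vanishing.

Fix a small $\theta>0$ and let $u\in U_q(H+P,\theta,F+G')$. The divisor $\Theta$ is independent of $q$, and $T$ is disjoint from $\Sigma$. So for $q\gg0$, Lemma \ref{lift} with $\fa'=\cO_V$ extends $u|_\Theta$ to a section $\tilde u$ of $N$. By \eqref{sat} and \eqref{tr}, $\Tr\tilde u$ is a section of $M-T$ which agrees with $\Tr u$ on $\Sigma$. By Lemma \ref{gen}, the space of these $\Tr u$ contains the product of $H^0(H_0)$ with a system generating $\cO(H+P-H_0)$ along $\Sigma$. Both assertions follow.
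\end{proof}

\begin{lem}[Connectedness]\label{conn}
Let $(V,B)$ be a projective thrifty model with $D$ semi-ample, and let $f\colon V\to Z$ be the associated contraction. Assume that $S\cap f^{-1}(z)$ is nonempty and disconnected. Then, over an \'etale neighborhood of $z$, the divisor $S$ is the disjoint union of two prime divisors, each of which maps to the base by a contraction.
\end{lem}

\begin{proof}
Replace $Z$ by a connected affine \'etale neighborhood such that $S$ is disconnected and each of its components meets the fiber over $z$. Let $\Sigma$ be the union of all connected components of $S$ but one, and let $T$ be a component of $S-\Sigma$. Choose a polarization with $F_S=0$ such that $F$ contains no stratum.

We first show that $A-jT$ is admissible whenever $j\ge0$ and $A-jT$ is big over $Z$. Choose a rational $j_1>j$ with $A-j_1T$ big. By Lemma \ref{toroidal}, both $A$ and $A-j_1T$ become admissible on a model $\widetilde V$ obtained by blowing up strata of $\Sigma$. This model has a polarization linearly equivalent to $l_0A-\widetilde F_S$, with $\widetilde F_S$ exceptional over $V$ and $\widetilde F$ a multiple of the pull-back of $F$. For $l\gg0$, all the divisors $lA-\widetilde F_S-iT$ with $0\le i\le lj_1$ are admissible. By Lemma \ref{step} and induction on $i$, their linear systems are good.

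Thus, at any given $x\in\Sigma$, the divisor $l(A-j_1T)$ on $V$ has a section whose order is bounded independently of the large divisible integer $l$. Fix $q$ greater than this bound and write $l=ql'$. Fix $A_1$ such that the Frobenius direct image of $\cO((1-q)K_V+qA_1)$ is globally generated. Multiply our section by sections of this sheaf and apply $\Tr$. We obtain a section of $l'(A-j_1T)+A_1$ which does not vanish at $x$. Hence, for large divisible $l'$, the base locus of this divisor contains no stratum of $\Sigma$. With $t=j/j_1$, the decomposition
$$
A-jT=t\Bigl(A-j_1T+\frac{A_1}{l'}\Bigr)+\Bigl((1-t)H-\frac{tA_1}{l'}\Bigr)+(1-t)F
$$
shows that $A-jT$ is admissible.

Now apply Lemma \ref{step} on $V$ itself, starting from $|A|$. Suppose that $A-jT$ is big for every $j$. Then $A$ has sections of bounded order at a point of $\Sigma\cap f^{-1}(z)$ and of arbitrarily large order along $T$. This contradicts Lemma \ref{izumi}, since $f^{-1}(z)$ is connected and meets $T$.

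Let $j$ be the first integer for which $A-jT$ is not big. Its sections define a dominant rational map $V\dashrightarrow Y$ over $Z$ with $\dim Y<n$, and this map is an immersion on $\Sigma\setminus F$. Therefore $\Sigma$ is irreducible and birational to $Y$. Since $k(Z)\subset k(Y)\subset k(V)$, the field $k(Z)$ is algebraically closed in $k(\Sigma)$. So $\Sigma\to Z$ is a contraction. The omitted connected component of $S$ was arbitrary, and the lemma follows.
\end{proof}

\subsection{Gluing}
The next proof follows the pattern of Koll\'ar's gluing theory \cite[Chapter 5]{kol2}. Theorem \ref{torsion} takes the place of the finiteness of pluricanonical representations.

\begin{thm}\label{glue}
Let $(V,B)$ be a projective thrifty model with $D$ nef. If $D$ is semi-ample on every stratum, then $D|_S$ is semi-ample.
\end{thm}

\begin{proof}
For each stratum $T$, let $f_T\colon T\to Z_T$ be the contraction defined by $D$. Choose $L=rD$ such that $L|_T=f_T^*L_T$ with $L_T$ very ample for all $T$. An inclusion $T'\subset T$ induces a finite map $Z_{T'}\to Z_T$, under which $L_T$ pulls back to $L_{T'}$.

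A \emph{piece} is a pair $(T,z)$ with $z\in Z_T$. A piece $(T',z')$ is \emph{below} $(T,z)$ if $T'\subset T$ and $z'$ maps to $z$. A piece is \emph{minimal} if no other piece is below it. If the fibers of two pieces meet, then some minimal piece is below both.

Let $\partial T$ be the union of the strata properly contained in $T$. Suppose that $f_T^{-1}(z)\cap\partial T$ is nonempty and disconnected for some $z$. Consider $\coprod Z_{T_i}\to Z_T$, where $T_i$ runs over the components of $\partial T$ dominating $Z_T$. By Lemma \ref{conn}, this finite map has degree two and is \'etale over $z$. Its source is normal, so it has an involution $\iota_T$, which lifts to the bundles $L_{T_i}$. The same lemma shows that exactly two pieces lie strictly below $(T,z)$. Both are minimal, and $\iota_T$ exchanges them.

Let $\mathcal G$ be the groupoid of isomorphisms between the pairs $(Z_T,L_T)$ generated by these finitely many involutions. All minimal pieces below a given piece $(T,z)$ lie in one $\mathcal G$-orbit. We have just seen this when $f_T^{-1}(z)\cap\partial T$ is disconnected, and it is clear when this set is empty. When it is connected, it is a connected union of fibers of smaller pieces, and we use induction on $\dim T$. Consequently, all minimal pieces within one equivalence class of $S$ lie in one orbit.

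We show that $\mathcal G$ is finite. Let $\gamma\in\mathcal G$ be an automorphism of $(Z_T,L_T)$, and let $z\in Z_T$ be a fixed point. Writing $\gamma$ as a composite of the involutions gives a closed chain of fibers in $S$. By Theorem \ref{torsion}, a power of $L$ is trivial on their union. A trivialization is constant on each reduced fiber, so it is preserved at each step of the chain. Thus $\gamma$ acts on $L_T|_z$ by a root of unity. The same holds for every power of $\gamma$ at its fixed points.

As $p>0$, some power of $\gamma$ generates a dense subgroup of a torus in $\operatorname{GL}(H^0(L_T))$. This torus acts trivially on the fibers of $L_T$ at its fixed points. For a general one-parameter subgroup, the largest and smallest weights on $H^0(L_T)$ occur on such fibers. Hence the torus is trivial, and $\gamma$ has finite order. A finitely generated periodic linear group over any field is finite \cite[(9.9)]{lam}. So $\mathcal G$ is finite.

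Each minimal piece lies below only finitely many pieces. Every equivalence class of $S$ is therefore a finite union of fibers. We conclude by Theorem \ref{torsion} and Lemma \ref{crit} (2).
\end{proof}

\section{On abundant log canonical divisors}\label{sec6}

\begin{thm}\label{extend}
Let $(V,B)$ be a model. If $D$ is nef and abundant and $D|_S$ is semi-ample, then $D$ is semi-ample.
\end{thm}

\begin{proof}
If $\kappa=\kappa(D)=0$, then $D\sim_\Q0$. So assume that $\kappa>0$. By Theorem \ref{torsion}, it suffices to verify (a) and (b) of Lemma \ref{crit} (3).

\emph{Step 1: the fixed data.} As in \cite[Proposition 2.1]{kaw}, there are a birational morphism $\pi_0\colon X'\to V$ and a contraction $f\colon X'\to Y$ of normal projective varieties with $\pi_0^*D\sim_\Q f^*P$, where $P$ is nef and big. This needs no resolution. Take an equidimensional model of the Iitaka fibration and write $\pi_0^*D\sim_\Q f^*H'+R$, with $H'$ ample and $R\ge0$. The equality $\nu=\kappa$ forces $R$ to be vertical. Since $R$ is $f$-nef, Zariski's lemma shows that it is the pull-back of a $\Q$-divisor. That divisor is $\Q$-Cartier, being locally a rational multiple of a norm from a finite multisection.

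Enlarge $r$ so that $rP$ is Cartier and $\pi_0^*(rD)\sim f^*(rP)$. Below, $j$, $m$, $m_1$ and $\ell$ are multiples of $r$. Take $H_Y$ as in Lemma \ref{base} for $rP$, and write $m_1P\sim3H_Y+G_0$ with $G_0\ge0$. Put
$$
W_{m,d}=H^0(Y,d(mP-G_0))\subset H^0(V,dmD).
$$
Let $\fa$ be the base ideal of $W_{m_1,1}$ on $V$, so that $\fa\cO_{X'}=\cO(-f^*G_0)$.

We blow up strata and modify $X'$ accordingly. We may then assume that $\fa=\fa'\cO(-G_S)$ and $\fa'\supset\cO(-G')$ as in Lemma \ref{toroidal}, with $\Sigma=S$. We may also fix a polarization such that $G=F+G'$ contains no stratum.

Choose a rational $0<\theta<1/2$ small enough for Lemma \ref{gen}, such that $H-E-\theta G-nH_0$ and $H-E-S-\theta G-nH_0$ are ample. Let $g$ be the sum of the coefficients of $G_S$. Put
$$
c_0=2n+2\max_x\mult_x(K_V^{\rm abs}+D^{\rm abs}+E+G_S),
$$
where the superscript replaces coefficients by their absolute values. Choose a rational $\varepsilon>0$ and then an integer $\rho$ with
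$$
\varepsilon(2g+1)<\theta,\qquad\varepsilon\rho\ge c_0+2 .
$$

\emph{Step 2: sections vanishing at a point.} Let $W_{m,d}(x)\subset W_{m,d}$ consist of the sections of order at least $d\rho$ at $x\in V$. Let $\Bs_{m,d}(x)\subset V$ be the image under $\pi_0f^{-1}$ of its base locus as a subsystem of $|d(mP-G_0)|$. Replacing $d$ by a multiple can only shrink this set. We prove two assertions.
\begin{enumerate}
\item[(i)] Every $x$ lies in a connected $D$-trivial closed set $Z_x$ such that, for each $m\gg0$, we have $\Bs_{m,d}(x)\subset Z_x$ for some $d$.
\item[(ii)] Let $Z$ be a $D$-trivial closed set and $m_2$ an integer. There are a $D$-trivial closed set $Z^*$ and finitely many pairs $(m,d)$ with $m\ge m_2$, such that each $x'\notin Z^*$ satisfies $\Bs_{m,d}(x')\cap Z=\emptyset$ for one of these pairs.
\end{enumerate}

For (i), choose a point $\hat x$ of the exceptional divisor of the blow-up of $x$ at which the map to $X'$ is defined. Let $y\in Y$ be its image. A section on $V$ has order at $\hat x$ at most twice its order at $x$. Thus the elements of $W_{m,d}$ lying in $\fm_y^{2d\rho}$ belong to $W_{m,d}(x)$.

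The ideal $\fc_{y,2\rho}$ is a finite sum of base ideals, so $\fc_{y,2\rho}\otimes\cO(mP+2H_Y)$ is globally generated for $m\gg0$. Let $\fc$ be its factor whose zero set is the connected component through $y$. On the blow-up of $\fc$, the divisor $mP+2H_Y-C_\fc$ is nef: it is generated away from the other components, and it is ample on them. Hence $mP-G_0-C_\fc$ is ample for $m\gg0$. Its large multiples prove (i), with $Z_x$ the image of the zero set of $\fc$ under $\pi_0f^{-1}$.

For (ii), the set of $x'$ with $\Bs_{m,d}(x')\cap Z=\emptyset$ is constructible. By (i), these countably many sets contain every point which is not equivalent to a point of $Z$. By Lemma \ref{base}, the remaining points lie in a countable union of $D$-trivial closed sets. So each subvariety which is not $D$-trivial has a dense open subset contained in one of our constructible sets. Noetherian induction gives (ii).

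\emph{Step 3: lifting from $S$.} Assume that $S\neq\emptyset$, and fix $x$, $m$, $d$ and $\ell\ge2+\varepsilon m$. Let $s_0\neq0$ be a section on $S$ of a nonnegative multiple of $rD$ which vanishes on $\Bs_{m,d}(x)\cap S$. Put $V^\circ=V\setminus(\Bs_{m,d}(x)\cup\{s_0=0\})$. We prove:
\begin{quote}
$(*)$ For every integer $\tau\ge0$, some $|jD+A|$ has a subsystem which is good on $V^\circ$ for $\Sigma=S$ and whose members have order at least $\tau$ at $x$. If $s_0=1$, we can take $j=\tau\ell$.
\end{quote}
For $\tau=0$ take $|A|$. Suppose that we have such a system for $\tau$, in $|M|$ with $M=jD+A$, and let $\fd$ be its base ideal. The base ideal of $W_{m,d}(x)$ on $V$ has the form $\fb=\fb'\cO(-dG_S)$. On $V^\circ$, the ideals $\fb'$ and $\fa'^{\,d}$ have the same integral closure. Let $\pi$ be the normalized blow-up of $\fd\fb'$. For a fixed large $c$, put $a=q-c$, $b=\lceil\varepsilon q/d\rceil$ and
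\begin{gather*}
N=\lfloor(1-q)D\rfloor+q(M+\ell D)-cF,\\
\Theta=S+bdG_S,\qquad C=aC_\fd+bC_{\fb'}.
\end{gather*}
Then $\pi^*(N-\Theta)-C$ equals
$$
a(\pi^*M-C_\fd)+b(dm\pi^*D-C_\fb)+\pi^*(cH-S+\lfloor n_qD\rfloor),
$$
where $n_q=cj+q\ell+1-q-bdm\ge0$ for $q\gg0$. The first two divisors in parentheses are nef, and their sum with $\pi^*H$ is ample. By Fujita vanishing, this divisor has no $H^1$ for $q\gg0$, even after adding a nef divisor.

The coefficients of $\Theta$ have sum $h=\varepsilon gq+O(1)$. By the choice of $\varepsilon$, each $u\in U_q(M+\ell D-F,\theta,G)$ is a section of $N-(a+2h)F-(bd+h)G'$. For a large power $q'\ge q$ of $p$, the section $s_0^{q'}$ extends to a section $s$ on $\Theta$. Lemma \ref{lift} lifts $s^iu$ to a section $\tilde u$ vanishing along $C$, with the same $i$ for all $u$.

By \eqref{sat} and \eqref{tr}, $\Tr\tilde u$ is a section of some $j'D+A$, and it restricts to $s_0^{iq'/q}\Tr u$ on $S\cap V^\circ$. Here $j'=j+\ell$ if $s_0=1$. By Lemma \ref{gen}, these sections form a system which is good on $V^\circ$. The order of $\tilde u$ at $x$ is at least $a\tau+bd(\rho-\mult_xG_S)$. So by \eqref{val}, the order of $\Tr\tilde u$ at $x$ is at least
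$$
\tau+\varepsilon(\rho-\mult_xG_S)-\mult_xE-n-o(1)\ge\tau+1 .
$$
This proves $(*)$.

\emph{Step 4: points equivalent to a point of $S$.} Let $z\in S$, and let $Z\subset S$ be the fiber through $z$ of the morphism defined by $D|_S$. Take $Z^*$ as in (ii) and let $x'\notin Z^*$. Since $\Bs_{m,d}(x')$ misses $Z$, we can apply $(*)$ to $x'$ with $s_0(z)\ne0$. We obtain sections of the divisors $jD+A$ with bounded order at $z$ and unbounded order at $x'$. By Lemma \ref{izumi}, $x'$ is not equivalent to $z$. So the class of $z$ lies in $Z^*$, and (b) holds for it.

Let $W$ be a subvariety whose very general point $x$ is equivalent to a point $z\in S$. We claim that $D$ is semi-ample on the normalization of $W$, which gives (a) for $W$. This is clear if $W\subset S$. Otherwise, spread out a connected $D$-trivial curve through $x$ and $z$, and compactify using the Hilbert scheme. We get a family of connected $D$-trivial curves over a normal projective variety, with two sections. One maps onto $W$ and the other maps into $S$. The claim follows from Lemma \ref{crit} (1).

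\emph{Step 5: the other points.} Let $x$ be equivalent to no point of $S$, so that $Z_x\cap S=\emptyset$. Apply (ii) to $Z=Z_x$, with $m_2$ so large that (i) holds at $x$ for all $m\ge m_2$. Fix $\ell$ with $\ell\ge2+\varepsilon m$ for the finitely many resulting $m$.

Let $x'\notin Z^*$. For one of these $m$ and a suitable $d$, we have $\Bs_{m,d}(x)\subset Z_x$ and $\Bs_{m,d}(x')\cap Z_x=\emptyset$. The base ideal $\fb$ of $W_{m,d}(x)+W_{m,d}(x')$ then has the same integral closure as $\fa^d$. Hence there is a constant $c$ with $\fb^b\supset\fa^{d(b+c)}$ for all $b$.

Let $j$ be a large multiple of $\ell$ and put $M=jD+A$. Let $\tau\ge0$ be the largest integer such that the sections $\sigma$ of $M$ with $\ord_x\sigma+\ord_{x'}\sigma\ge\tau$ have a base ideal $\fd$ satisfying
\begin{equation}\label{q}
\fd\supset\cO(-F-S)+\cO(-2F).
\end{equation}
We claim that $\tau\ge j/\ell$.

Apply Lemma \ref{weight} to $\fd$, $\fb$ and the weight $w=\ord_x+\ord_{x'}$ on rational functions. For a divisor $N$, write $w(N)=\mult_xN+\mult_{x'}N$. We may take
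$$
t=\tau-w(M),\quad\beta=\rho-mw(D),\quad w_H=-w(H),\quad c_w=2n+|w(K_V)|.
$$
So $\Tr H^0(\mathcal F_q)$ is spanned by sections of $M$ whose orders at $x$ and $x'$ add up to at least
$$
(1-\delta)\tau+\varepsilon\rho+w(D)+\delta w(F)-c_w-o(1)\ge(1-\delta)\tau+1 .
$$
Put $e_q=\lceil\theta q\rceil$. For $q\gg0$ we have
$$
\fd^a\supset\cO(-(a-e_q)(F+S)-2e_qF),\qquad\fb^b\supset\cO(-e_q(S+G')).
$$
Therefore $H^0(\mathcal F_q)\supset U_q(M-F-S,\theta,G)$. By Lemma \ref{gen}, the base ideal of the new sections contains $\cO(-F-S)$.

If $S\neq\emptyset$, we add the sections of $M$ given by $(*)$ with $s_0=1$. They have order at least $j/\ell$ at $x$, and their base ideal contains $\cO(-F)$ modulo $\cO(-S)$. In either case the resulting system satisfies \eqref{q}. Thus $\tau\ge\min\{(1-\delta)\tau+1,\,j/\ell\}$. As $1/\delta\ge j/\ell$, the claim follows.

By \eqref{q}, one of the sections defining $\fd$ has order at most $2\mult_{x'}F$ at $x'$. Its order at $x$ is then at least $j/\ell-2\mult_{x'}F$. Let $j\to\infty$ and apply Lemma \ref{izumi}. First, $x'$ is not equivalent to $x$. So the class of $x$ lies in $Z^*$, which completes the proof of (b). Second, every curve $C\ni x$ with $D\cdot C>0$ contains a point $x'\notin Z^*$, and therefore
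$$
D\cdot C\ge\frac1\ell\mult_xC .
$$
Let $W\ni x$ be a subvariety which contains no $D$-trivial curve through $x$. Then $D|_W$ has positive Seshadri constant at $x$, so it is big. Together with Step 4, this proves (a).
\end{proof}

\begin{proof}[Proof of the main theorem]
We show by induction on the dimension that $D$ is semi-ample on every thrifty model $(V,B)$ such that $D$ is nef, and is abundant on $V$ and on all strata. By induction, $D$ is semi-ample on each stratum. By Theorem \ref{glue} it is semi-ample on $S$, and by Theorem \ref{extend} it is semi-ample on $V$. Apply this to a thrifty model of $(X,\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lc}]
Parts (1) and (2) are Theorems \ref{torsion} and \ref{extend} on a log resolution, whose fibers are connected. For (3), take $f\colon X'\to Y$ and $P$ as in Step 1 above. Since $Y$ is a surface, the subvarieties on which $P$ is not big form a $P$-trivial closed set $Z$. By (1), $f^*P$ is torsion on $f^{-1}(Z)$. Hence $P|_Z$ is semi-ample, and so is $P$ by Keel's theorem.
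\end{proof}

\begin{proof}[Proof of Corollary \ref{four}]
Put $D=K_X+\Delta$. If $\kappa(D)\ge3$, then $D$ is abundant. Abundance holds for lc pairs of dimension at most three when $p>42$ \cite{tan2,bwx}. So $D$ is log abundant, and Theorem \ref{main} applies.

If $\kappa(D)=2$, let $W$ be a log resolution of the generic fiber of the Iitaka fibration. It carries an lc boundary with $K_W+\Delta_W=D|_W+E_W$, where $E_W\ge0$ is exceptional over $X$. Thus $\kappa(K_W+\Delta_W)=0$. An lc surface over any field of characteristic $p$ with pseudo-effective log canonical divisor has a good minimal model \cite{tan1,tan2}. It follows that the nef divisor $D|_W$ is numerically trivial. Hence $\nu(D)=2$, and Theorem \ref{lc} (3) applies.
\end{proof}

\end{document}
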